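\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title[Empty simplices of rational homology spheres]
{Rational homology spheres with too many empty simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nagel proved the conjecture of Kalai, Kleinschmidt, and Lee that the Billera-Lee polytopes
maximize the number of empty simplices among the simplicial polytopes with a given
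$h$-vector. We show that this statement extends to the homology spheres over a field if and
only if the field has characteristic two. In every other characteristic it fails by the
largest possible order of magnitude. For $d/2<j\le (4d-3)/7$ and for $d=2j-1\ge 7$, we
construct rational homology $(d-1)$-spheres that have the $h$-vector of a polytope, $F$
facets, and on the order of $F^{1+1/j}$ empty $j$-simplices. A polytope has at most $F$ of
them. The key is a periodic embedding theorem for $k$-dimensional complexes in dimension
$2k$, which holds after inverting $2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be a finite simplicial complex of dimension $d-1$ with $f_i$ faces of dimension
$i$. Its $h$-vector $\underline h=(h_0,\ldots,h_d)$ is given by
\[
\sum_{i=0}^d h_i z^i=\sum_{i=0}^d f_{i-1}z^i(1-z)^{d-i}.
\]
In particular, $h_0+\cdots+h_d=f_{d-1}$. One calls $\Delta$ a \emph{homology sphere} over a
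ring if the link of each face $\sigma$, including $\sigma=\emptyset$, has the homology of
$S^{d-1-|\sigma|}$ with coefficients in that ring. Over a field $K$ these are the
Gorenstein$^*$ complexes. Up to taking cones, they are exactly the complexes whose
Stanley-Reisner ring $K[\Delta]$ is Gorenstein (cf.\ \cite{BH}, Section 5.6).

The basic examples are the boundaries of simplicial $d$-polytopes, and a guiding question of
the subject is which numerical properties of polytopes are shared by all homology spheres.
The Dehn-Sommerville equations and the Upper Bound Theorem are shared, over every field.
Two finer results on polytopes rest on the Hard Lefschetz Theorem. The first is the
$g$-theorem of Billera and Lee \cite{BL} and Stanley \cite{St}. It says that the $h$-vectors
of simplicial $d$-polytopes are the \emph{SI-sequences}, that is, the symmetric sequences
for which $g_0=1$ and $g_i=h_i-h_{i-1}$, $1\le i\le d/2$, form an O-sequence. Each
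SI-sequence $\underline h$ is realized by a Billera-Lee polytope $P_{BL}(\underline h)$.

The second result concerns non-faces. An \emph{empty $j$-simplex}, or missing $j$-face, of
$\Delta$ is a set of $j+1$ vertices that is not a face although all its proper subsets are.
We write $n_j(\Delta)$ for the number of these sets. It is the graded Betti number
$\beta_{1,j+1}$ of $K[\Delta]$. Building on his work with Migliore \cite{MN}, Nagel settled
a conjecture of Kalai, Kleinschmidt, and Lee (\cite{Ka}, Conjecture 2):

\begin{theorem}[\cite{Na}, Theorem 2.3]\label{thm-nagel}
If $P$ is a simplicial polytope with $h$-vector $\underline h$, then
$n_j(P)\le n_j(P_{BL}(\underline h))$ for all $j$.
\end{theorem}

He also computed the right-hand side. For $j>d/2$ it equals $h_j-h_{j+1}$, so it is at most
the number of facets. For later work on these numbers we refer to \cite{NZ}.

Lefschetz theorems for spheres have since been obtained by Adiprasito \cite{Ad} and, in
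characteristic two, by Papadakis and Petrotou \cite{PP} (cf.\ also \cite{KX}). As a
consequence, Theorem \ref{thm-nagel} holds for all homology spheres over $\Z/2$. It has been
expected that the same theory governs the homology spheres over any field, and a Lefschetz
theorem in this generality was announced in \cite{APP}. Our main result shows that already
the numerical consequences of such a theorem are false.

\begin{theorem}\label{thm-main}
Let $d$ and $j$ be integers such that
\[
\frac d2<j\le\frac{4d-3}{7}\qquad\text{or}\qquad d=2j-1\ge 7 .
\]
Then there are a constant $C$ and simplicial complexes $\Delta_n$, $n\ge1$, with the
following properties:
\begin{itemize}
\item[(a)] $\Delta_n$ is a homology $(d-1)$-sphere over $\Z[\frac12]$, and hence over every
field whose characteristic is not two;
\item[(b)] the $h$-vector of $\Delta_n$ is an SI-sequence;
\item[(c)] $\Delta_n$ has at most $Cn^{j}$ facets and at least $n^{j+1}$ empty
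$j$-simplices.
\end{itemize}
\end{theorem}

An admissible $j$ exists for every odd $d\ge7$ and every even $d\ge20$. The exponent in (c)
is optimal: it is the one that the Kruskal-Katona theorem allows for an arbitrary complex.
Thus the conjecture of Kalai, Kleinschmidt, and Lee holds for the homology spheres over $K$
if and only if $\chara K=2$ (Corollary \ref{cor-char}). In algebraic terms, the bounds of
Migliore and Nagel on graded Betti numbers fail by an unbounded factor for Gorenstein
Stanley-Reisner rings over $\mathbb Q$ that have the Hilbert function of a polytope.

In Section \ref{sec-conj} we collect the known upper bounds and draw these conclusions. The
remaining sections contain the proof of Theorem \ref{thm-main}. A complex has many empty
simplices if it contains a very dense induced subcomplex. In a sphere this is prevented by
van Kampen's embedding obstruction. However, that obstruction has order two (cf.\
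\cite{Me}), a fact that Avramidi, Okun, and Schreve \cite{AOS} exploited to disprove the
Singer conjecture modulo odd primes. Here we have to remove the obstruction at a cost that
is only linear in the size of the subcomplex. In Section \ref{sec-acyclic} we show that it
suffices to embed a polyhedron that maps onto the subcomplex with $\Z[\frac12]$-acyclic
fibres. In Section \ref{sec-embed} we construct such polyhedra periodically (Theorem
\ref{thm-embed}), which gives the control of the size. In Section \ref{sec-many} we apply
this to a periodic hyperplane arrangement, and we reach larger values of $j$ by joining
homology balls. We conclude with the questions that remain open.

\section{The conjecture of Kalai, Kleinschmidt, and Lee for homology spheres}
\label{sec-conj}

The purpose of this section is to compare Theorem \ref{thm-main} with the available upper
bounds. We first isolate the part of the argument of \cite{MN} and \cite{Na} that concerns
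large empty simplices.

\begin{lemma}\label{lem-lef}
Let $\Delta$ be a homology $(d-1)$-sphere over $K$, and let $A$ be the quotient of
$K[\Delta]$ by a linear system of parameters. If $1\le j\le d$ and multiplication
$\times\ell:[A]_{d-j}\to[A]_{d-j+1}$ by some linear form $\ell$ is injective, then
$n_j(\Delta)\le h_j-h_{j+1}$.
\end{lemma}

\begin{proof}
Write $A=S/J$, where $S$ is the polynomial ring modulo the parameters. Since these form a
regular sequence, $n_j(\Delta)$ is the dimension of $[J]_{j+1}/[S]_1[J]_j$. By Gorenstein
duality, $\times\ell:[A]_{j-1}\to[A]_j$ is surjective. Hence
$[S]_{j+1}=\ell[S]_j+[S]_1[J]_j$. It follows that $f\mapsto\ell f$ induces a surjection from
the kernel of $\times\ell:[A]_j\to[A]_{j+1}$ onto $[J]_{j+1}/[S]_1[J]_j$. It also follows
that this multiplication map is surjective, so its kernel has dimension $h_j-h_{j+1}$.
\end{proof}

The next statements are direct consequences of known results.

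\begin{proposition}\label{prop-known}
Let $\Delta$ be a pure complex of dimension $d-1$ with $F$ facets and $h$-vector
$\underline h$, and let $1\le j\le d$.
\begin{itemize}
\item[(a)] If $\Delta$ is a homology sphere over a field of characteristic two, then
$\underline h$ is an SI-sequence and $n_j(\Delta)\le n_j(P_{BL}(\underline h))$. If also
$j>d/2$, then $n_j(\Delta)\le h_j-h_{j+1}\le F$.
\item[(b)] If $\Delta$ is a homology sphere over $\Z[\frac12]$ and $j\ge(2d+1)/3$, then
$n_j(\Delta)\le h_j-h_{j+1}\le F$.
\item[(c)] In any case, $n_j(\Delta)\le c\,F^{1+1/j}$, where $c$ depends only on $d$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) After a field extension, the Stanley-Reisner ring has an Artinian reduction with the
Strong Lefschetz property (\cite{PP}, \cite{KX}). Thus $\underline h$ is an SI-sequence, and
the bounds of \cite{Na}, Theorem 3.17, for Gorenstein algebras with the Weak Lefschetz
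property apply. By \cite{Na}, Corollary 4.6, the first Betti numbers of
$P_{BL}(\underline h)$ attain them. The last claim follows from Lemma \ref{lem-lef}.

(b) Karu, Larson, and Stapledon \cite{KLS} showed for homology spheres in characteristic
$p$ that, in the generic Artinian reduction, multiplication by the sum of the variables is
injective in all degrees $i\le(d-1)/p$. Use $p=3$ and Lemma \ref{lem-lef}.

(c) There are at most $\binom dj F$ faces with $j$ vertices, and they include all
$j$-subsets of the empty $j$-simplices. Now apply the Kruskal-Katona theorem.
\end{proof}

Granting Theorem \ref{thm-main}, we can now say over which fields the conjecture is true.

\begin{corollary}\label{cor-char}
For a field $K$, the following conditions are equivalent:
\begin{itemize}
\item[(a)] $n_j(\Delta)\le n_j(P_{BL}(\underline h))$ for all $j$ and all homology spheres
$\Delta$ over $K$ whose $h$-vector $\underline h$ is an SI-sequence;
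\item[(b)] $\chara K=2$.
\end{itemize}
More precisely, fix $d$ and $j$ as in Theorem \ref{thm-main}. The maximal number of empty
$j$-simplices of a homology $(d-1)$-sphere over $K$ with at most $F$ facets is at most $F$
if $\chara K=2$, and it is $\Theta(F^{1+1/j})$ otherwise.
\end{corollary}

\begin{proof}
Proposition \ref{prop-known} gives the upper bounds and shows that (b) implies (a). It also
shows that a polytope with the $h$-vector of $\Delta_n$ has at most $Cn^j$ empty
$j$-simplices. So $\Delta_n$ violates (a) if $\chara K\neq2$ and $n>C$. For the lower bound,
take the largest $n$ with $Cn^j\le F$.
\end{proof}

\begin{remark}\label{rem-APP}
Let $\chara K\ne2$ and $n>C$. By Lemma \ref{lem-lef}, no Artinian reduction of
$K[\Delta_n]$ has a linear form that acts injectively in degree $d-j$. This degree can be as
small as roughly $3d/7$. In particular, Theorem \ref{thm-main} contradicts the Lefschetz
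theorem announced in \cite{APP} for fields of characteristic other than two (cf.\ also Remark
\ref{rem-flores}). The results in characteristic two are not affected.
\end{remark}

\section{Acyclic quotients of spheres}\label{sec-acyclic}

In this section we explain how to produce a small homology sphere with a prescribed induced
subcomplex. For piecewise linear (PL) topology we refer to \cite{RS} and \cite{Ze}.

\begin{notation}
(i) From now on, homology is taken with coefficients in $\Z[\frac12]$ unless other
coefficients are displayed, and homology spheres are meant over this ring. We use the same
letter for a complex and its polyhedron, and we write $\#\Delta$ for the number of faces of
$\Delta$. The \emph{carrier} of a point is the smallest face containing it.

(ii) A space is \emph{acyclic} if it has the homology of a point. A PL map is
\emph{acyclic} if it is proper and all its fibres are acyclic. In particular, it is
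surjective.
\end{notation}

By the Vietoris-Begle theorem, an acyclic map $\varphi$ induces isomorphisms
$H_*(\varphi^{-1}(U))\cong H_*(U)$ for all compact subpolyhedra $U$, and hence also for all
open subsets $U$. Therefore compositions of acyclic maps are acyclic.

If $\varphi$ is simplicial and $x$ has carrier $\rho$, then $\varphi^{-1}(x)$ is a polytopal
complex whose poset of non-empty faces is
\begin{equation}\label{eq-fibre}
\{\tau \mid \varphi(\tau)=\rho\}.
\end{equation}
The following fact is well known (cf.\ \cite{WJR}). We include the short argument.

\begin{lemma}\label{lem-last}
Let $T$ be a locally finite complex with a partial order on its vertices that is total on
each face. Let $T'$ be a derived subdivision, with vertices $b_\sigma$ for
$\emptyset\ne\sigma\in T$. Then the simplicial map $\lambda:T'\to T$,
$b_\sigma\mapsto\min\sigma$, is acyclic.
\end{lemma}

\begin{proof}
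Let $\rho=\{v_0<\cdots<v_m\}$ and $\rho_i=\{v_i,\ldots,v_m\}$. The poset \eqref{eq-fibre}
consists of the chains of faces whose set of minima is $\rho$. In such a chain, every member
with minimum $v_i$ contains $\rho_i$. Let $\mathcal P_i$ be the subposet of chains whose
members with minimum in $\rho_i$ are exactly $\rho_i,\ldots,\rho_m$. Then
$\mathcal P_{m+1}$ is the whole poset and $\mathcal P_0$ is a point. If
$c\in\mathcal P_{i+1}$, then $c\cup\{\rho_i\}\in\mathcal P_{i+1}$. Deleting the other members
with minimum $v_i$ gives a chain $r(c)\in\mathcal P_i$. Both operations preserve inclusions,
and $c\subseteq c\cup\{\rho_i\}\supseteq r(c)$. Thus $\mathcal P_{i+1}$ deformation retracts
to $\mathcal P_i$, and the fibre is contractible.
\end{proof}

\begin{lemma}\label{lem-simplicial}
Let $\psi:E\to T$ be an acyclic PL map of finite complexes. Then there is an acyclic PL map
$\lambda:T\to T$, sending each face into itself, such that $\lambda\circ\psi$ is a simplicial
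map from a subdivision of $E$ to $T$.
\end{lemma}

\begin{proof}
We use three standard facts (\cite{Ze}, Chapter 1). The map $\psi$ is simplicial for suitable
subdivisions of $E$ and $T$. Every subdivision of $T$ is refined by an iterated derived
subdivision $T^{(s)}$. A subdivision of the target of a simplicial map lifts to a subdivision
of the source. Hence $\psi$ maps a subdivision of $E$ simplicially to some $T^{(s)}$. Let
$\lambda$ be a composition $T^{(s)}\to\cdots\to T'\to T$ of maps as in Lemma \ref{lem-last}.
\end{proof}

The next result combines Wilder's theorem that acyclic images of manifolds are homology
manifolds \cite{Wi} with the relative derived subdivisions used by Adiprasito and
Pat\'akov\'a \cite{AP}.

\begin{proposition}\label{prop-quot}
Let $Y$ be a triangulated $m$-sphere, $E\subseteq Y$ a subcomplex, and $\varphi:E\to\Sigma$
an acyclic simplicial map. Then $\Sigma$ is an induced subcomplex of a homology $m$-sphere
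$\Delta$ such that, for a constant $c$ depending only on $m$:
\begin{itemize}
\item[(a)] $\#\Delta\le c\cdot\#Y$;
\item[(b)] each vertex $w$ of $\Sigma$ lies in at most $c\cdot N_w$ faces of $\Delta$, where
$N_w$ is the number of faces of $Y$ having a vertex in $\varphi^{-1}(w)$.
\end{itemize}
\end{proposition}

\begin{proof}
Subdivide stellarly all faces of $Y$ that are not in $E$, in order of decreasing dimension.
In the resulting complex $Y_1$ the subcomplex $E$ is induced. Repeating the operation gives a
complex $Y_2$ with faces
\[
\tau\cup\{b_{\sigma_1},\ldots,b_{\sigma_l}\}\qquad(l\ge0),
\]
where $\tau\in E$ may be empty, the $\sigma_i$ are faces of $Y_1$ outside $E$, and
$\tau\subset\sigma_1\subset\cdots\subset\sigma_l$. Let $\Delta$ be the complex whose faces
are the sets $\varphi(\tau)\cup\{b_{\sigma_1},\ldots,b_{\sigma_l}\}$. It contains $\Sigma$ as
an induced subcomplex, and $\varphi$ extends to a simplicial surjection $f:Y_2\to\Delta$.
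Each face of $Y$ is divided into a bounded number of faces of $Y_2$. This gives (a) and (b).

Over $\Sigma$, the fibres of $f$ are those of $\varphi$. Consider a face
$\rho\cup\{b_{\sigma_1},\ldots,b_{\sigma_l}\}$ of $\Delta$ with $l\ge1$. As $E$ is induced in
$Y_1$, the vertices of $\sigma_1$ that lie in $E$ and map into $\rho$ form a face of $E$. So
the poset \eqref{eq-fibre} has a largest element, and the fibre is a polytope. We conclude
that $f$ is acyclic. Hence $\Delta$ has the homology of $S^m$. Moreover, if $x\in\Delta$ has
carrier $\sigma$, then duality in $Y$ gives
\[
\widetilde H_{i-|\sigma|}(\lk_\Delta\sigma)\cong H_i(\Delta,\Delta\setminus x)
\cong H_i(Y,Y\setminus f^{-1}(x))\cong H^{m-i}(f^{-1}(x)).
\]
The last group is $\Z[\frac12]$ if $i=m$ and zero otherwise, as required.
\end{proof}

\section{A periodic embedding theorem}\label{sec-embed}

The goal of this section is to construct the polyhedra $E$ needed in Proposition
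\ref{prop-quot}. We fix integers $k\ge3$ and $0\le r\le2k-1$, and a lattice $\Gamma$ in
$\R^r$. It acts on $\R^r\subseteq\R^{2k-1}\subset\R^{2k}$ by translations.

A closed polyhedron in $\R^{2k}$ is called \emph{periodic} if it is invariant under a
subgroup of finite index in $\Gamma$ and has compact quotient. A family of compact polyhedra
is periodic if such a subgroup permutes it with finitely many orbits. A map is periodic if it
is equivariant for such a subgroup. We will replace $\Gamma$ finitely many times by a
subgroup of finite index, and we call this \emph{shrinking} $\Gamma$. All choices are made
for representatives of the orbits and are then translated.

\begin{theorem}\label{thm-embed}
Let $Z$ be a locally finite complex of dimension at most $k$ on which $\Gamma$ acts
simplicially and freely with finitely many orbits of faces. Then there are a periodic
polyhedron $E\subset\R^{2k}$ and a periodic acyclic PL map $\psi:E\to Z$.
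\end{theorem}

The idea is to replace the middle of each $k$-face by two sheets that are mirror images of
each other. Then double points come in pairs with opposite signs. Joining the sheets by a
tube allows us to cancel these pairs. After attaching a disk, the only homology that has been
created is $2$-torsion. The disks are provided by general position.

\begin{lemma}\label{lem-disks}
Let $E\subset\R^{2k}$ be a periodic polyhedron of dimension at most $k$. Every periodic family
of disjoint PL circles in $E$ bounds a periodic family of disjoint embedded PL $2$-disks whose
interiors miss $E$.
\end{lemma}

\begin{proof}
Shrink $\Gamma$ so that its non-zero vectors are longer than the diameters of the circles. We
treat one orbit at a time, adding the disks already found to $E$. Given a circle $C$, take
the cone over $C$ with a general apex $w$. The lines through a point of $C$ and another point
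of $E$ cover a countable union of sets of dimension at most $k+2<2k$. If $w$ is on none of
these lines, then the cone is a disk that meets $E$ only in $C$. It meets its translate by
$0\neq\gamma\in\Gamma$ only if
\[
(1-s)a+sw=(1-t)b+tw+\gamma
\]
for some $a,b\in C$ and $s,t\in[0,1]$. The length of $\gamma$ excludes $s=t$. For $s\ne t$,
the equation confines $w$ to a set of dimension at most $4<2k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-embed}]
We proceed in five steps.
\smallskip

\emph{Step 1: A projection to $\R^{2k-1}$.}
Consider periodic maps $g$ to $\R^{2k-1}$ that are linear on the faces of a given invariant
triangulation of $Z$. They can be prescribed freely on representatives of the orbits of
vertices. Call $g$ \emph{generic} if, whenever the images of two faces $\alpha,\beta$ meet,
any set of at most $2k$ vertices of $\alpha\cup\beta$ has affinely independent images. Every
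$g$ can be made generic by an arbitrarily small periodic perturbation. Indeed, shrink
$\Gamma$ so that distinct vertices of faces whose images have distance at most one lie in
distinct orbits, and then move the representatives into general position.

Start with a map $g_0$ that is generic for the triangulation $Z$. If two faces share at least
two vertices, then they have at most $2k$ vertices together, so $g_0$ is injective on their
union. Let $T$ be the second barycentric subdivision of $Z$, and call the vertices of $Z$
\emph{old}. It follows that $g_0$ is injective on the closed star $\st(w,T)$ of each vertex
$w$ that is not old. This property survives small perturbations, because a facewise linear
map on a finite complex is injective if and only if disjoint faces have disjoint images. So
there is a map $g$ that is generic for $T$ and injective on these stars. From now on, faces
are faces of $T$.

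Suppose $x\ne y$ and $g(x)=g(y)$, and let $\alpha,\beta$ be the carriers. The difference of
the barycentric coordinates of $x$ and $y$ is an affine dependence, so
$|\alpha\cup\beta|\ge2k+1$. Up to symmetry, there are two cases:
\begin{itemize}
\item[(i)] $\alpha$ is a $k$-face and $\beta$ is a disjoint $(k-1)$-face. Then the
dependence is unique up to scaling, so $\alpha$ and $\beta$ determine $(x,y)$.
\item[(ii)] $\alpha$ and $\beta$ are $k$-faces. They are disjoint, or they share exactly one
vertex, and this vertex is old. We say that $\alpha$ and $\beta$ \emph{cross}.
\end{itemize}
If $\sigma$ and $\tau$ cross, then their images span $\R^{2k-1}$. Hence
\[
D(\sigma,\tau)=\{(x,y)\in\sigma\times\tau\mid g(x)=g(y)\}
\]
is a segment whose interior lies in the interior of $\sigma\times\tau$. If there is a common
vertex $v$, then $(v,v)$ is an endpoint. At any other endpoint we have $x\ne y$, so $x$ is
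interior to $\sigma$ or $y$ is interior to $\tau$. There are only finitely many orbits of
pairs of faces as in (i) and (ii).
\smallskip

\emph{Step 2: Two sheets.}
Let $\eps>0$ be small and let $c_{\sigma,i}$ be positive constants. On a $k$-face $\sigma$
with barycentric coordinates $t_0,\ldots,t_k$, put
\[
\eta=\max\bigl\{0,\ \min_i\,c_{\sigma,i}(t_i-\eps)\bigr\},
\]
and put $\eta=0$ on the smaller faces. Thus $\eta$ is positive exactly on the interiors of
the simplices $\sigma_\eps=\{t_0,\ldots,t_k\ge\eps\}\subset\sigma$.

Choose $\eps$ so small that $\eta$ is positive at the following points: the points $x$ in
case (i), both coordinates of the midpoint of each $D(\sigma,\tau)$, and at least one
coordinate of each endpoint other than $(v,v)$. Each of the conditions $\eta(x)>0$ and
$\eta(y)>0$ defines an interval in $D(\sigma,\tau)$. Hence $\eta(x)=\eta(y)=0$ holds nowhere
on $D(\sigma,\tau)$ if the faces are disjoint. If they share $v$, then it holds exactly on a
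closed subsegment starting at $(v,v)$. Let $D_v\subset\st(v,T)$ consist of $v$ and the
coordinates of all points of these subsegments. It is a finite union of straight segments
issuing from $v$, and $g(D_v)$ is such a union issuing from $g(v)$. So both sets are
contractible.

Now define
\[
Z_1=\{(x,t)\in Z\times\R \mid |t|=\eta(x)\},\qquad
G:Z_1\to\R^{2k},\quad G(x,t)=(g(x),t).
\]
The polyhedron $Z_1$ arises from $Z$ by replacing each $\sigma_\eps$ with a $k$-sphere. This
sphere has equator $\partial\sigma_\eps$ and open hemispheres $\sigma^+$ and $\sigma^-$. The
map $G$ makes two kinds of identifications. It identifies some points within each $D_v$. It
also identifies $(x,t)$ with $(y,t)$, and $(x,-t)$ with $(y,-t)$, whenever
$(x,y)\in D(\sigma,\tau)$ and $t=\eta(x)=\eta(y)>0$.

We may assume that distinct $k$-faces whose images meet lie in distinct orbits, and we choose
the constants $c_{\sigma,i}$ in general position. Then each equation
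\[
c_{\sigma,i}(t_i(x)-\eps)=c_{\tau,l}(t_l(y)-\eps)>0
\]
has at most one solution on $D(\sigma,\tau)$. Furthermore, no third function
$c_{\sigma',i'}(t_{i'}-\eps)$ takes the same value at a point of $\sigma'$ with the same image
under $g$, since this would determine $c_{\sigma',i'}$. Hence each face is involved in only
finitely many identifications of the second kind. At each of them exactly two sheets meet,
both are linear nearby, and they meet in an isolated point. So these are transverse double
points.

Orient each $k$-face $\sigma$, and lift the orientation to both $\sigma^+$ and $\sigma^-$. The
reflection in the last coordinate interchanges the images of $\sigma^+$ and $\sigma^-$ and
respects their orientations. The same is true for $\tau^+$ and $\tau^-$. Since it reverses
the orientation of $\R^{2k}$, the two double points $(g(x),t)$ and $(g(x),-t)$ have opposite
signs. We call them a \emph{mirror pair}.
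\smallskip

\emph{Step 3: Removing the mirror pairs.}
For each $k$-face $\sigma$, remove a small open disk from each of $\sigma^+$ and $\sigma^-$,
away from the double points. Join the two boundary spheres by a tube $S^{k-1}\times[0,1]$ in
such a way that the orientations of $\sigma^+$ and $\sigma^-$ extend over the tube. This gives
a connected oriented open $k$-manifold $P_\sigma$. Denote the resulting polyhedron by $Z_2$.

We extend $G$ over the tubes without new identifications. To do so, join the centers of the
two disks by an arc in $\R^{2k}$ that otherwise misses $G(Z_1)$ and the other arcs, and run
the tube along this arc. Since the codimension $k$ is at least two, both ways of matching the
orientations can be realized.

For each mirror pair, join its two preimages in $P_\sigma$ by an arc in $P_\sigma$, and do the
same in $P_\tau$. As $k\ge3$, all these arcs can be chosen disjoint. Their images form a
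periodic family of disjoint circles. By Lemma \ref{lem-disks}, the circles bound disjoint
disks whose interiors miss $G(Z_2)$. Small regular neighborhoods of the disks are disjoint
$2k$-balls. Each of them meets $G(Z_2)$ in two locally flat $k$-disks, which intersect
transversely in two points of opposite signs. Because $k\ge3$, the Whitney lemma (\cite{RS},
Theorem 5.12) separates the two $k$-disks by moving one of them inside the ball. After these
moves, the only identifications made by $G:Z_2\to\R^{2k}$ are those within the sets $D_v$.
\smallskip

\emph{Step 4: Making the inserted pieces acyclic.}
The closed manifold $N_\sigma=P_\sigma\cup\partial\sigma_\eps$ is a $k$-sphere with one
handle. An orientation of the sphere agrees with the lifted orientation on exactly one of
$\sigma^+$ and $\sigma^-$. Therefore $N_\sigma$ is the non-orientable $S^{k-1}$-bundle over
the circle. Its non-zero reduced integral homology groups are
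\[
H_1(N_\sigma;\Z)=\Z\qquad\text{and}\qquad H_{k-1}(N_\sigma;\Z)=\Z/2 .
\]
Choose a circle in $N_\sigma$ that generates $H_1(N_\sigma;\Z)$ and misses the sets $D_v$,
which have dimension at most one. Attaching a $2$-disk along it gives a polyhedron $M_\sigma$
that is acyclic over $\Z[\frac12]$. Let $Z_3$ be the union of $Z_2$ and these disks. By Lemma
\ref{lem-disks}, $G$ extends to $Z_3$ without new identifications. Observe that $Z_3$ arises
from $Z$ by replacing each $\sigma_\eps$ with $M_\sigma$, glued along $\partial\sigma_\eps$.
We set $E=G(Z_3)$.
\smallskip

\emph{Step 5: The acyclic map.}
We first collapse the simplices $\sigma_\eps$. Order the vertices of $\sigma$, and give the
collar $\partial\sigma\times[0,1]$ between $\partial\sigma$ and $\partial\sigma_\eps$ the
staircase triangulation in which outer vertices precede inner vertices. Map the collar
simplicially onto the cone over $\partial\sigma$ by fixing the outer vertices and sending the
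inner ones to the barycenter $b$ of $\sigma$. Send $\sigma_\eps$ to $b$ as well. The fibre
over $b$ is $\sigma_\eps$. For a non-empty face $\rho$ of $\partial\sigma$, the poset
\eqref{eq-fibre} belonging to $\rho\cup\{b\}$ is closed under adding the inner copy of
$\max\rho$, so it is contractible. Together with the identity on the smaller faces, we get an
acyclic map $\kappa:Z\to Z$ that preserves each face of $T$.

Let $\lambda$ be the map of Lemma \ref{lem-last} from $T$ to the first barycentric
subdivision of $Z$, whose vertices we order by inclusion of the corresponding faces. It sends
$\st(v,T)$ to $v$ for each old vertex $v$. Thus $\pi=\lambda\circ\kappa:Z\to Z$ is acyclic,
and it is constant on each $\sigma_\eps$ and on each $D_v$.

Define $\psi_0:Z_3\to Z$ to be the constant $\pi(\sigma_\eps)$ on $M_\sigma$ and to be $\pi$
elsewhere. Each fibre of $\psi_0$ arises from a fibre of $\pi$ by replacing some of the
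simplices $\sigma_\eps$ with $M_\sigma$. The identity of $\partial\sigma_\eps$ extends to a map
$M_\sigma\to\sigma_\eps$ of acyclic spaces. By the Mayer-Vietoris sequence, such a replacement
does not change the homology. So $\psi_0$ is acyclic.

Since $\psi_0(D_v)=v$, there is a periodic PL map $\psi:E\to Z$ with $\psi\circ G=\psi_0$.
Except over the old vertices, its fibres are homeomorphic to those of $\psi_0$. For an old
vertex $v$, put $F=\psi_0^{-1}(v)$. As $D_v$ and $G(D_v)$ are contractible, we get
\[
\psi^{-1}(v)=G(F)\simeq G(F)/G(D_v)\cong F/D_v\simeq F .
\]
Hence $\psi$ is acyclic, and the proof is complete.
\end{proof}

\begin{remark}\label{rem-flores}
The case $r=0$ may serve as an illustration. Combined with Lemma \ref{lem-simplicial} and
Proposition \ref{prop-quot}, it shows that every finite $k$-dimensional complex $\Sigma$,
$k\ge3$, is an induced subcomplex of a homology $2k$-sphere $\Delta$ over $\Z[\frac12]$. Take
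for $\Sigma$ the van Kampen-Flores complex, the $k$-skeleton of a simplex with $2k+3$
vertices. Modulo any $2k+2$ linear forms, $K[\Sigma]$ is non-zero in degree $k+1$, and hence
so is $K[\Delta]$. Since $h_k=h_{k+1}$, this rules out a Lefschetz element (cf.\ \cite{NW}
for this connection between embeddability and Lefschetz properties). However, the case $r=0$
says nothing about the size of $\Delta$, so it does not violate any numerical bound. This is
why we need periodicity.
\end{remark}

\section{Homology spheres with many missing simplices}\label{sec-many}

We now return to empty simplices. We apply Theorem \ref{thm-embed} to the nerve of a periodic
hyperplane arrangement. All implied constants are independent of $n$.

\begin{proposition}\label{prop-middle}
Let $k\ge3$. For each $n\ge1$, there is a homology $2k$-sphere $\Delta$ with a vertex $w$ such
that:
\begin{itemize}
\item[(a)] $\#\Delta=O(n^{k+1})$ and $n_{k+1}(\Delta)\ge n^{k+2}$;
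\item[(b)] $w$ lies in $O(n^k)$ faces and in at least $n^{k+1}$ empty $(k+1)$-simplices.
\end{itemize}
\end{proposition}

\begin{proof}
Consider the affine space and the lattice
\[
H=\Bigl\{x\in\R^{k+2}\ \Big|\ \sum_{i=0}^{k+1}x_i=\tfrac12\Bigr\},\qquad
\Gamma=\Bigl\{x\in\Z^{k+2}\ \Big|\ \sum_{i=0}^{k+1}x_i=0\Bigr\}.
\]
Let $\Sigma$ be the complex on the vertex set $\{0,\ldots,k+1\}\times\Z$ whose faces are the
sets of at most $k+1$ vertices with distinct first entries. For a non-empty face $\rho$, put
\[
H_\rho=\{x\in H\mid x_i=a\text{ for all }(i,a)\in\rho\}.
\]
This is an affine space of dimension $k+1-|\rho|$. Hence
\[
Z=\bigcup_{\rho}\ \rho\times H_\rho\ \subset\ \Sigma\times H
\]
has dimension $k$. The hyperplanes $x_i=a$, $a\in\Z$, cut $H$ into polytopes. So $Z$ is a
locally finite polytopal complex, on which $\Gamma$ acts freely with finitely many orbits of
cells. Order its vertices $((i,a),x)$ lexicographically by $(x,i)$. This order is invariant,
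so the associated pulling triangulation of $Z$ is invariant as well. It has no new vertices.
Hence the projection $p:Z\to\Sigma$ is simplicial.

Let $Q_n$ be the convex set of points in $H$ with $|x_i|\le(k+2)n$ for all $i$. Then
$Z_n=Z\cap(\Sigma\times Q_n)$ is a finite subcomplex of $Z$. Put $\Sigma_n=p(Z_n)$. The fibres
of $p:Z_n\to\Sigma_n$ are the non-empty sets $H_\rho\cap Q_n$. They are convex, so this map is
acyclic.

For $a\in\{1,\ldots,n\}^{k+2}$, the set $\{(0,a_0),\ldots,(k+1,a_{k+1})\}$ is not a face of
$\Sigma$. If $\rho$ is obtained from it by omitting one element, then $H_\rho$ is a point of
$Q_n$, so $\rho\in\Sigma_n$. This gives $n^{k+2}$ empty $(k+1)$-simplices of $\Sigma_n$, and
$n^{k+1}$ of them contain the vertex $w=(0,1)$.

Identify $H$ affinely with $\R^{k+1}$. As $k+1\le2k-1$, Theorem \ref{thm-embed} provides a
periodic acyclic map $\psi:E\to Z$ with $E\subset\R^{2k}$. Shrink $\Gamma$ so that $\psi$ is
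equivariant and $Z/\Gamma$ is a simplicial complex. After a linear change of coordinates, we
have $\Gamma=\Z^{k+1}$, and $E$ lies in the interior of the slab
$W=\R^{k+1}\times[-1,1]^{k-1}$. Triangulate the compact manifold $W/\Gamma$ so that $E/\Gamma$
and the images of the walls of $[0,1]^{k+1}\times[-1,1]^{k-1}$ are subcomplexes. The map
$E/\Gamma\to Z/\Gamma$ has the same fibres as $\psi$. Apply Lemma \ref{lem-simplicial} to it,
extend the resulting subdivision to $W/\Gamma$, and lift everything to $W$. Thus we may assume
that $E$ is a subcomplex of an invariant triangulation of $W$ and that $\psi:E\to Z$ is
simplicial, equivariant, and acyclic. These data do not depend on $n$.

Since $E/\Gamma$ is compact, each point $y\in E$ has bounded distance from the $H$-coordinate
of $\psi(y)$. So there is an integer $c$ such that, for all $n$, the subcomplex
$E_n=\psi^{-1}(Z_n)$ lies in the interior of the triangulated ball
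\[
B_n=[-cn,cn]^{k+1}\times[-1,1]^{k-1}.
\]
Adding a cone over $\partial B_n$ gives a $2k$-sphere $Y_n$ with $O(n^{k+1})$ faces. The map
$\varphi=p\circ\psi:E_n\to\Sigma_n$ is simplicial and acyclic. The fibre of
$p:Z_n\to\Sigma_n$ over $w$ is the intersection of a single hyperplane with $Q_n$, so it has
$O(n^k)$ vertices. By periodicity, $\varphi^{-1}(w)$ also has $O(n^k)$ vertices, and each of
them lies in a bounded number of faces of $Y_n$.

Now Proposition \ref{prop-quot} gives a homology $2k$-sphere $\Delta$ with the claimed face
counts. Since $\Sigma_n$ is an induced subcomplex, its empty simplices are empty in $\Delta$.
\end{proof}

This settles the dimension just above the middle. In order to increase $j$ relative to $d$ we
use part (b) and pass to balls.

Recall that a \emph{homology $(a-1)$-ball} is a complex $B$ with a subcomplex $\partial B$
such that $\partial B$ is a homology $(a-2)$-sphere, $\lk_B\sigma$ is acyclic for
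$\sigma\in\partial B$, and $\lk_B\sigma$ has the homology of $S^{a-1-|\sigma|}$ for all other
faces $\sigma$. The latter are called \emph{interior}. A minimal interior face with at least
two vertices is an empty simplex of $\partial B$.

\begin{definition}
A pair $(a,e)$ of positive integers is \emph{attainable} if, for each $n\ge1$, there is a
homology $(a-1)$-ball $B$ that has at least $n^e$ minimal interior faces with $e$ vertices and
satisfies
\[
\#B=O(n^e)\qquad\text{and}\qquad\#\partial B=O(n^{e-1}).
\]
\end{definition}

\begin{lemma}\label{lem-attain}
The pairs $(2,1)$ and $(7,4)$ are attainable, and so is the sum of any two attainable pairs.
\end{lemma}

\begin{proof}
For $(2,1)$, take a path with $n$ interior vertices. For $(7,4)$, let $\Delta$ and $w$ be as
in Proposition \ref{prop-middle} with $k=3$. Deleting the vertex $w$ from the homology sphere
$\Delta$ leaves a homology $6$-ball $B$ with $\partial B=\lk_\Delta w$. If $S$ is an empty
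simplex of $\Delta$ containing $w$, then $S\setminus\{w\}$ is a minimal interior face of $B$.
So Proposition \ref{prop-middle} gives the required counts.

Now let $B$ and $B'$ be balls for $(a,e)$ and $(a',e')$. Their join is a homology
$(a+a'-1)$-ball with boundary
\[
\partial(B*B')=(\partial B*B')\cup(B*\partial B').
\]
Indeed, the links in $B*B'$ are joins of links, so they have the right homology. Consider the
link of $\sigma\cup\sigma'$ in $\partial(B*B')$. If one of $\sigma,\sigma'$ is interior, it is
a join of two complexes with the homology of spheres. Otherwise, it is a union of two acyclic
complexes that meet in $\lk_{\partial B}\sigma*\lk_{\partial B'}\sigma'$. In both cases it has
the homology of a sphere of dimension $a+a'-2-|\sigma|-|\sigma'|$.

The minimal interior faces of $B*B'$ are the unions of a minimal interior face of $B$ and one
of $B'$. Finally, $\#(B*B')=O(n^{e+e'})$ and $\#\partial(B*B')=O(n^{e+e'-1})$.
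\end{proof}

We are ready to prove the main result.

\begin{proof}[Proof of Theorem \ref{thm-main}]
We first find a homology $(d-1)$-sphere $\Delta$ with $O(n^j)$ faces and at least $n^{j+1}$
empty $j$-simplices. We distinguish two cases.
\smallskip

\emph{Case 1}: Let $d=2j-1\ge7$. Then we use Proposition \ref{prop-middle} with $k=j-1$.
\smallskip

\emph{Case 2}: Let $d/2<j\le(4d-3)/7$. Then $m=2j+1-d$ is positive, $s=4d-7j-3$ is
non-negative, and
\[
m\cdot(7,4)+s\cdot(2,1)=(d+1,\ j+1).
\]
By Lemma \ref{lem-attain}, this pair is attainable. Let $\Delta$ be the boundary of a
corresponding ball.
\smallskip

It remains to adjust the $h$-vector. Let $F=O(n^j)$ be the number of facets of $\Delta$, and
put $u=\lfloor d/2\rfloor$. As $\Delta$ is Cohen-Macaulay over $\mathbb Q$, we have
$0\le h_i\le F$, and thus $|g_i(\Delta)|\le F$. Any sequence $(1,g_1,\ldots,g_u)$ of positive
integers with $g_1\ge\cdots\ge g_u$ is an O-sequence. So, by \cite{BL}, there is a simplicial
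$d$-polytope $P$ with
\[
g_i(P)=3F(u+1-i)\qquad(1\le i\le u).
\]
It has $O(F)$ facets. Let $\Delta_n$ be a connected sum of $\Delta$ and $\partial P$ along a
facet. This is a homology sphere with $O(n^j)$ facets, and the empty $j$-simplices of $\Delta$
remain empty in it. Its $h$-vector is symmetric. Moreover,
$g_i(\Delta_n)=g_i(\Delta)+g_i(P)$ for $2\le i\le u$, and
$g_1(\Delta_n)=g_1(\Delta)+g_1(P)+1$. These numbers are positive and decreasing. Hence the
$h$-vector of $\Delta_n$ is an SI-sequence.
\end{proof}

\begin{remark}
(i) For homology spheres over $\Z[\frac12]$, the inequality $n_j\le h_j-h_{j+1}$ fails for
$d/2<j\le(4d-3)/7$. By Proposition \ref{prop-known}(b), it holds for $j\ge(2d+1)/3$. We have
not determined the threshold between these two ranges. Our construction also leaves open what
happens for spheres of dimension four, where the Whitney lemma is not available.

(ii) Our spheres were arranged to have the $h$-vectors of polytopes. We do not know whether
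the $h$-vector of every rational homology sphere is an SI-sequence. By Remark \ref{rem-APP}, a
proof of this cannot go through the Weak Lefschetz property of the Stanley-Reisner ring.
\end{remark}

\end{document}
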